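# The Grigorchuk group and Thompson's group $F$ do not have finite decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infinite finitely generated group that coarsely contains its own square does not have finite decomposition complexity (FDC), nor even straight FDC. The same holds for every finitely generated branch group. In particular, Thompson's group $F$ and the first Grigorchuk group do not have FDC, so neither amenability nor property A implies FDC. We also show that polynomial growth is the exact volume threshold that forces FDC for graphs, and that the ordinal hierarchy of decomposition complexity does not collapse for groups. The proof alternates algebraic subdivision and squeezing of controlled chain complexes.

## 1. Introduction

A collection of subsets of a metric space is *$R$-disjoint* if distinct members are at distance greater than $R$. A family $\mathcal X$ of metric spaces *$R$-decomposes* over a family $\mathcal Y$ if every member of $\mathcal X$ is the union of two $R$-disjoint collections of subspaces belonging to $\mathcal Y$. A family is *bounded* if its members have uniformly bounded diameter.

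Let $\mathfrak D_0$ be the class of bounded families. For an ordinal $\alpha>0$, let $\mathfrak D_\alpha$ be the class of families that, for every $R$, $R$-decompose over a family in $\bigcup_{\beta<\alpha}\mathfrak D_\beta$.

- A space $X$ has **finite decomposition complexity** (FDC) if $\{X\}\in\mathfrak D_\alpha$ for some countable ordinal $\alpha$ [GTY1].
- A space $X$ has **straight FDC** (sFDC) if for every sequence $R_1<R_2<\cdots$ there are $n$ and families $\{X\}=\mathcal X_0,\dots,\mathcal X_n$ such that $\mathcal X_{i-1}$ $R_i$-decomposes over $\mathcal X_i$ and $\mathcal X_n$ is bounded [DZ].

Countable groups always carry a proper left-invariant metric.

Guentner, Tessera and Yu introduced FDC and proved the stable Borel conjecture for closed aspherical manifolds whose fundamental group has it [GTY1]. It is also the geometric hypothesis in the injectivity theorems for $K$- and $L$-theoretic assembly maps in [RTY, Ka].

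### Previous results

- FDC holds for spaces of finite asymptotic dimension, countable linear groups and countable elementary amenable groups. For groups it is preserved by subgroups, extensions, amalgams, HNN extensions and direct unions [GTY1, GTY2].
- Each of FDC, weak FDC and Dranishnikov's asymptotic property C [Dr] implies sFDC, and sFDC implies Yu's property A [DZ, RR].
- Graphs of polynomial growth have finite asymptotic dimension [Pa], and hence FDC.
- Groups without property A, such as Gromov's random groups [Gro], do not have sFDC. To my knowledge, failure of property A was the only known obstruction to FDC for groups or for spaces of bounded geometry.
- Wu and Chen [WC] showed that Thompson's group $F$ fails FDC for the non-proper word metric of its standard infinite generating set. This does not decide whether the group $F$ has FDC.

Three questions remained open.

1. Does every countable amenable group have FDC? In particular, does the Grigorchuk group [GTY2]?
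2. Does Thompson's group $F$ have FDC (see [WC])?
3. Does property A imply sFDC [DZ]?

### New results

The answer to all three is no. Call a sequence $\Gamma_0,\Gamma_1,\dots$ of unbounded connected graphs a **product tower** if $\Gamma_{i+1}\times\Gamma_{i+1}$ coarsely embeds in $\Gamma_i$ for every $i$.

**Theorem A.** *If a term of a product tower coarsely embeds in a metric space $X$, then $X$ does not have sFDC.*

**Corollary B.** *The following groups do not have sFDC. Hence they have none of FDC, weak FDC and asymptotic property C.*

1. *Every infinite finitely generated group $G$ such that $G\times G$ coarsely embeds in $G$, and every countable group containing such a group. Examples are Thompson's groups $F$, $T$ and $V$.*
2. *Every finitely generated branch group, for example the first Grigorchuk group.*

*Consequently there is a finitely presented amenable group without sFDC, and property A does not imply sFDC. There is also a free amenable action on a compact Hausdorff space that does not have finite dynamical complexity in the sense of [GWY].*

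The next theorem shows that no growth bound weaker than polynomial forces sFDC.

**Theorem C.** *Let $f(r)\to\infty$. There is a connected graph of maximum degree $3$, without sFDC, in which every ball of sufficiently large radius $r$ has at most $r^{f(r)}$ vertices.*

The method also gives lower bounds for groups that do have FDC.

**Theorem D.** *For every countable ordinal $\alpha$ there is a finitely generated elementary amenable group $G$ with $\{G\}\notin\mathfrak D_\alpha$.*

Finally, we obtain a coarse counterpart of Kropholler's finiteness theorem for hierarchically decomposable groups [Kr].

**Theorem E.** *A group of type $FP_\infty$ over $\mathbb F_2$ that contains $\mathbb Z^n$ for every $n$ does not have sFDC.*

### The method

Flats of every dimension are no obstruction by themselves, since $\mathbb Z\wr\mathbb Z$ has FDC. The difficulty is that high-dimensional cubes appear only at large scales, where a decomposition made at a small scale gives no information.

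We use the scheme of Adams-Florou's thesis [AF], which builds on Ranicki and Weiss [RW]. There, chain complexes are parametrised by a simplicial complex. Local contractibility lets one transport them to a subdivision, and a squeezing theorem then restores control. Here the simplicial complex is spanned by the pieces of a decomposition, and the proof has three steps.

- **Subdivision (Lemma 2).** Locally, one round of decomposition is a simplicial map with contractible point inverses. So controlled chain maps lift through it.
- **Obstruction (Lemma 3).** Certain test complexes admit no low-dimensional controlled map to a partition into uniformly bounded pieces.
- **Squeezing (Lemma 4).** A test complex at an arbitrarily large scale maps, in a range of degrees, to a test complex at a fixed scale.

The squeezing theorem of [AF] does not apply in this setting. Its replacement, Lemma 4, and the test complexes are the main new constructions. The proof of Theorem A is self-contained.

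## 2. Conventions

All chain complexes are $\mathbb Z$-graded and over $\mathbb F_2$, so there are no signs. As a metric space, a connected graph is its vertex set with the path metric. Products carry the maximum metric, and $B(x,s)$ is the closed ball.

A map $u$ is a *coarse embedding* if
$$\rho_-(\operatorname{dist}(x,y))\le \operatorname{dist}(ux,uy)\le\rho_+(\operatorname{dist}(x,y))$$
for nondecreasing real functions $\rho_\pm$ with $\rho_-\to\infty$. Composites and finite products of coarse embeddings are coarse embeddings. So is a map obtained from one by changing a single value, and so is the inclusion of a subgroup in a countable group.

Let $\mathcal P$ be a partition of a metric space $X$. An **$R$-refinement** of $\mathcal P$ is a partition $\mathcal P'$ refining $\mathcal P$ such that, for each $Y\in\mathcal P$, the members of $\mathcal P'$ inside $Y$ form two $R$-disjoint collections.

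Decompositions give refinements, in the following sense.

> **(∗)** Suppose each member of $\mathcal P$ is a subspace of a member of $\mathcal X$, and $\mathcal X$ $R$-decomposes over $\mathcal Y$. Then $\mathcal P$ has an $R$-refinement each of whose members is a subspace of a member of $\mathcal Y$.

To see this, intersect the two given collections with $Y\in\mathcal P$. Remove the union of the first collection from each set of the second, and discard empty sets.

## 3. Controlled complexes and subdivision

Consider graded vector spaces with a homogeneous basis, in which every basis element $c$ has a *position* $|c|\in X$. A linear map $g$ between such spaces has *propagation at most $r$* if $\operatorname{dist}(|c|,|c'|)\le r$ whenever $c'$ occurs in $g(c)$. It is *controlled* if it has finite propagation in each degree.

A **complex over $X$** is such a graded space $C$, with a controlled differential $\partial$ and a distinguished cycle $\omega\in C_0$. A coarse embedding $u:X\to X'$ turns it into a complex $u_*C$ over $X'$ by applying $u$ to the positions.

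For a set $S$, let $\Delta(S)$ be the simplicial complex of all nonempty finite subsets of $S$. Write $C_*\Delta(S)$ for its unaugmented chain complex, and $\varepsilon:C_0\Delta(S)\to\mathbb F_2$ for the sum of the coefficients.

**Definition.** A partition $\mathcal P$ of $X$ **$(d,s)$-carries** a complex $C$ over $X$ if there is a chain map $\varphi:C\to C_*\Delta(\mathcal P)$ such that:

- **(a)** $\varepsilon\varphi(\omega)=1$;
- **(b)** $\varphi$ vanishes in degrees greater than $d$;
- **(c)** for each basis element $c$, every vertex $Y\in\mathcal P$ of every simplex occurring in $\varphi(c)$ meets $B(|c|,s)$.

**Lemma 1 (pull-back).** *Let $g:C'\to C$ be a controlled linear map of degree zero between complexes over $X$. Suppose that $g(\omega')=\omega$ and that $\partial g=g\partial$ on $C'_q$ for all $q\le d+1$. Then for each $s$ there is $s'$ such that every partition that $(d,s)$-carries $C$ also $(d,s')$-carries $C'$.*

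*Proof.* The map $\varphi g$ commutes with $\partial$ on $C'_q$ for $q\le d+1$. For $q\ge d+2$, both $\partial\varphi g$ and $\varphi g\partial$ vanish on $C'_q$ by (b). So $\varphi g$ is a chain map, and it satisfies (a) and (b). It satisfies (c) with $s'$ equal to $s$ plus the propagation of $g$ in degrees $0,\dots,d$. ∎

**Lemma 2 (subdivision).** *Given a complex $C$ over $X$ and numbers $d,s$, there are $R$ and $s'$ with the following property. If $\mathcal P$ $(d,s)$-carries $C$, then every $R$-refinement $\mathcal P'$ of $\mathcal P$ $(2d+1,s')$-carries $C$.*

*Proof.* Let $r$ bound the propagation of $\partial$ in degrees $1,\dots,2d+2$. Put
$$s'=s+(2d+2)r,\qquad R=2s'+1.$$
Let $p:\mathcal P'\to\mathcal P$ send each piece to the piece containing it. It induces a chain map $p_*:C_*\Delta(\mathcal P')\to C_*\Delta(\mathcal P)$.

*The local picture.* Let $B\subset X$ be nonempty and of diameter at most $R$. Let $\mathcal P_B$ and $\mathcal P'_B$ be the sets of pieces meeting $B$. The map $p:\mathcal P'_B\to\mathcal P_B$ is onto. Its fibres have at most two elements, because $B$ meets at most one member of an $R$-disjoint collection.

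Let $L(B)$ be the $d$-skeleton of $\Delta(\mathcal P_B)$, and let $L'(B)$ be its preimage in $\Delta(\mathcal P'_B)$. Then
$$\dim L'(B)\le 2d+1.$$
Choose a section $j:\mathcal P_B\to\mathcal P'_B$ of $p$. For every simplex $\tau$ of $L'(B)$, the set $\tau\cup jp(\tau)$ is again a simplex of $L'(B)$. So $jp$ is contiguous to the identity, while $pj$ is the identity. Hence
$$p_*:C_*L'(B)\to C_*L(B)\quad\text{is onto and has acyclic kernel.}\tag{1}$$

*The lift.* Let $\varphi$ be as in the definition, and put $\varphi'=0$ in negative degrees. For a basis element $c$ of degree $q$ with $0\le q\le 2d+2$, let $B_c=B(|c|,s+qr)$. This ball has diameter at most $R$. By induction on $q$ we construct $\varphi'(c)\in C_qL'(B_c)$ with
$$p_*\varphi'(c)=\varphi(c),\qquad \partial\varphi'(c)=\varphi'(\partial c).$$

By (b) and (c), $\varphi(c)\in C_qL(B_c)$. By (1), it has a lift $y\in C_qL'(B_c)$. If $q=0$, put $\varphi'(c)=y$.

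If $q>0$, then $B_{c'}\subset B_c$ for every $c'$ occurring in $\partial c$. So $\varphi'(\partial c)$ is a cycle in $L'(B_c)$, and $\partial y+\varphi'(\partial c)$ is a cycle in the kernel of (1). It therefore equals $\partial y'$ for some $y'$ in that kernel. Put $\varphi'(c)=y+y'$.

In degree $2d+2$ the chain $\varphi'(c)$ is zero, since $\dim L'(B_c)\le 2d+1$. Thus $\varphi'$ extends by zero to a chain map on all of $C$. It satisfies (b) and (c) with parameters $(2d+1,s')$. It satisfies (a) because $\varepsilon p_*=\varepsilon$. ∎

## 4. The test complexes

Let $\Gamma$ be a connected graph with base vertex $o$, and let $C(\Gamma)$ be its cellular chain complex. Position each vertex at itself and each edge at one of its endpoints. The basis of $C(\Gamma^N)=C(\Gamma)^{\otimes N}$ consists of the cubes of $\Gamma^N$, each positioned at one of its vertices. Write $\mathbf o=(o,\dots,o)$.

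Define a chain complex $Q=Q(\Gamma,N)$ by shifting $C(\Gamma^N)$ down one degree and adjoining one basis element $e$:
$$Q_q=C_{q+1}(\Gamma^N)\ \ (q\ne0),\qquad Q_0=C_1(\Gamma^N)\oplus\mathbb F_2e,\qquad \partial e=\mathbf o,\qquad |e|=\mathbf o .$$
Vertices have degree $-1$ in $Q$, edges have degree $0$, and squares have degree $1$.

Let $J\ge1$. In $Q^{\otimes J}$ the basis element $e^{\otimes J}$ occurs in no boundary, so the other basis elements span a subcomplex.

**Definition.** The complex $K(\Gamma,N,J)$ is this subcomplex shifted up one degree, with distinguished $0$-cycle $\omega=\partial(e^{\otimes J})$.

Each basis element $c_1\otimes\dots\otimes c_J$ has an *underlying cube* in $\Gamma^{NJ}$, obtained by reading $e$ as $\mathbf o$. Its position $(|c_1|,\dots,|c_J|)$ is a vertex of that cube. If the cube has dimension $k$ and exactly $m\ge1$ of the $c_j$ differ from $e$, then the element has degree $k-m+1$.

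The differential has propagation at most $1$, so $K(\Gamma,N,J)$ is a complex over $\Gamma^{NJ}$. For $J=1$ it is just $C(\Gamma^N)$, with $\omega=\mathbf o$.

The next lemma is a chain-level form of the Lebesgue covering theorem.

**Lemma 3 (obstruction).** *Let $\Gamma$ be unbounded, let $u:\Gamma^{NJ}\to X$ be a coarse embedding, and let $d<N$. Then no bounded partition of $X$ $(d,s)$-carries $u_*K(\Gamma,N,J)$, for any $s$.*

*Proof.* Suppose that a bounded partition $\mathcal P$ does, by means of $\varphi$. For $Y\in\mathcal P$ let
$$Y^+=\{x\in\Gamma^{NJ}: B(u(x),s)\cap Y\ne\emptyset\}.$$
These sets have diameter at most some $D$. Let $\Lambda\subset\Gamma$ be a finite geodesic path starting at $o$, of length greater than $D$. Restrict $\varphi$ to the finite-dimensional subcomplex $K=K(\Lambda,N,J)$. Its image is supported on a finite subcomplex $\Sigma\subset\Delta(\mathcal P)$ of dimension at most $d$.

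For a simplex $\sigma\in\Sigma$ and a coordinate $t\in\{1,\dots,NJ\}$, put
$$A_{\sigma,t}=\Lambda\cap\bigcap_{Y\in\sigma}\operatorname{pr}_t(Y^+),\qquad A_\sigma=\prod_tA_{\sigma,t}.$$
By the choice of $\Lambda$, each $A_{\sigma,t}$ omits a vertex of $\Lambda$.

The basis elements of $K$ whose underlying cube has no vertex in $A_\sigma$ span a subcomplex. Let $K^\sigma$ be the quotient by this subcomplex. If $\tau\subset\sigma$, then $A_\sigma\subset A_\tau$, so $K^\sigma$ is a quotient of $K^\tau$. We suppress these quotient maps from the notation.

*Claim: $H_q(K^\sigma)=0$ for $q<N$.*

Filter $K^\sigma$ by the number $m\in\{1,\dots,J\}$ of tensor factors different from $e$. The differential never decreases $m$. The associated graded complex is a direct sum, indexed by the possible sets of these $m$ factors.

Each summand is either zero or a tensor product of $Nm$ relative chain complexes $C(\Lambda,\Lambda_t)$, with degrees shifted by $1-m$. Here $\Lambda_t$ is the subgraph induced on the vertices outside $A_{\sigma,t}$. Since $\Lambda$ is connected and $\Lambda_t$ is nonempty, $C(\Lambda,\Lambda_t)$ has homology only in degree $1$.

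By the Künneth formula, the summand has homology only in degree $Nm+1-m$, which is at least $N$. The filtration is finite, so the claim follows.

Write $\tau\prec\sigma$ if $\tau$ is a face of $\sigma$ of codimension one. By induction on dimension, choose chains $z_\sigma\in K^\sigma_{\dim\sigma+1}$ for $\sigma\in\Sigma$ such that
$$\partial z_\sigma=\omega\quad(\dim\sigma=0),\qquad \partial z_\sigma=\sum_{\tau\prec\sigma}z_\tau\quad(\dim\sigma>0).$$
This is possible by the claim, because each right-hand side is a cycle of $K^\sigma$ of degree $\dim\sigma\le d<N$.

Let $\varphi_\sigma:K_{\dim\sigma}\to\mathbb F_2$ be the coefficient of $\sigma$ in $\varphi$. If $\varphi_\sigma(c)\neq0$ for a basis element $c$, then by (c) the position of $c$ in $\Lambda^{NJ}$ lies in $A_\sigma$. So $\varphi_\sigma$ factors through $K^\sigma$. Since $\varphi$ is a chain map,
$$\varphi_\tau\circ\partial=\sum_{\sigma\succ\tau}\varphi_\sigma\quad\text{on }K^\tau_{\dim\tau+1}.$$

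Put $S_k=\sum_{\dim\tau=k}\varphi_\tau(\partial z_\tau)$, summing over simplices of $\Sigma$. Then
$$S_k=\sum_{\dim\sigma=k+1}\varphi_\sigma\Big(\sum_{\tau\prec\sigma}z_\tau\Big)=S_{k+1}.$$
But $S_0=\varepsilon\varphi(\omega)=1$, while $S_{d+1}$ is an empty sum. This is a contradiction. ∎

## 5. Squeezing

Let $\Gamma,\Gamma'$ be connected graphs with base vertices $o,o'$. Let $\iota:(\Gamma')^M\to\Gamma$ be a coarse embedding. After changing one value, we may and always do assume that $\iota(\mathbf o')=o$. Write
$$\bar\iota=\iota\times\dots\times\iota:(\Gamma')^{MNJ}\to\Gamma^{NJ}.$$

**Lemma 4 (squeezing).** *There is a controlled linear map of degree zero*
$$g:\bar\iota_*K(\Gamma',M,NJ)\to K(\Gamma,N,J)$$
*that preserves the distinguished cycles and satisfies $\partial g=g\partial$ on chains of degree at most $N-J+1$.*

The essential point is that this range of degrees depends on neither $M$ nor $\iota$.

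*Proof.* Let $Q=Q(\Gamma,N)$ and $Q'=Q(\Gamma',M)$, with extra basis elements $e$ and $e'$. Let $\pi:Q'\to\mathbb F_2$ be the coefficient of $e'$. It is a chain map.

*One factor.* Define a chain map $a:Q'\to C(\Gamma)$ by $a(x)=\pi(x)\,o$. Define $h:Q'_q\to C_{q+1}(\Gamma)$ as follows:

- a vertex $v$ goes to the vertex $\iota(v)$;
- an edge $vw$ goes to the $1$-chain of a geodesic from $\iota(v)$ to $\iota(w)$;
- $e'$ and all cubes of dimension at least two go to $0$.

Then
$$b=a+\partial h+h\partial:Q'\to C(\Gamma)$$
is a chain map of degree zero. It vanishes on edges, and $b(e')=o+\iota(\mathbf o')=0$. So it vanishes on $Q'_0$. As $C(\Gamma)$ lives in degrees $0$ and $1$, the map $b$ vanishes outside degree $1$. Therefore
$$b^{\otimes N}:(Q')^{\otimes N}\to C(\Gamma^N)\quad\text{vanishes outside degree }N.\tag{2}$$

*$N$ factors.* Put
$$H=\sum_{i=1}^N b^{\otimes(i-1)}\otimes h\otimes a^{\otimes(N-i)}.$$
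This maps $((Q')^{\otimes N})_q$ to $C_{q+1}(\Gamma^N)\subset Q_q$. Since $\partial h+h\partial=a+b$, a telescoping sum gives
$$\partial H+H\partial=a^{\otimes N}+b^{\otimes N}.$$
Define a map of degree zero $\theta:(Q')^{\otimes N}\to Q$ by
$$\theta(x)=H(x)+\pi^{\otimes N}(x)\,e .$$
We have $\pi^{\otimes N}(x)\,\partial e=a^{\otimes N}(x)$ and $\pi^{\otimes N}\partial=0$. Hence
$$\partial\theta+\theta\partial=b^{\otimes N},$$
where $C_q(\Gamma^N)$ is regarded as a subspace of $Q_{q-1}$.

*$NJ$ factors.* Let $\Theta=\theta^{\otimes J}:(Q')^{\otimes NJ}\to Q^{\otimes J}$. Then
$$\partial\Theta+\Theta\partial=\sum_{j=1}^J\theta^{\otimes(j-1)}\otimes b^{\otimes N}\otimes\theta^{\otimes(J-j)}.\tag{3}$$
Suppose the $j$th term is nonzero on $x_1\otimes\dots\otimes x_J$, where each $x_l\in(Q')^{\otimes N}$ is homogeneous. By (2), $\deg x_j=N$. For $l\ne j$ we have $\deg x_l\ge-1$, because $Q$ vanishes below degree $-1$. So the total degree is at least $N-J+1$. Thus $\Theta$ commutes with $\partial$ on chains of degree at most $N-J$.

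The only basis element whose image under $\Theta$ involves $e^{\otimes J}$ is $(e')^{\otimes NJ}$. So $\Theta$ restricts, after the shift, to a map $g$ between the test complexes. It commutes with $\partial$ in degrees at most $N-J+1$.

Since $h(e')=0$, we have $\Theta((e')^{\otimes NJ})=e^{\otimes J}$. Since $b(e')=0$, the right-hand side of (3) vanishes on $(e')^{\otimes NJ}$. Hence $g(\omega')=\omega$.

*Control.* Choose $L$ such that $\iota$ sends points at distance at most $1$ to points at distance at most $L$. Position $Q'$ over $\Gamma$ by means of $\iota$. Then $a$, $h$ and $b$ have propagation at most $2L$. In the maximum metric the same bound holds for $H$, $\theta$ and $\Theta$. ∎

Combining subdivision and squeezing gives one round of the argument. The order of the quantifiers matters: $R$ does not depend on $\Gamma'$, $M$ or $\iota$, and neither constant depends on the partition.

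**Proposition 5.** *Let $u:\Gamma^{NJ}\to X$ be a coarse embedding, let $s\geq 0$, and suppose that $N\ge J+2d+1$. There is $R$ such that, for every connected graph $\Gamma'$ and every coarse embedding $\iota:(\Gamma')^M\to\Gamma$, there is $s'$ with the following property.*

*If $\mathcal P$ $(d,s)$-carries $u_*K(\Gamma,N,J)$, then every $R$-refinement of $\mathcal P$ $(2d+1,s')$-carries $(u\bar\iota)_*K(\Gamma',M,NJ)$.*

*Proof.* Lemma 2 gives $R$ and $s''$ such that every $R$-refinement of such a $\mathcal P$ $(2d+1,s'')$-carries $u_*K(\Gamma,N,J)$. The map $g$ of Lemma 4 remains controlled over $X$. It commutes with $\partial$ in degrees up to $N-J+1\ge(2d+1)+1$. Now apply Lemma 1. ∎

## 6. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Define integers by $d_0=0$, $J_0=1$ and
$$N_i=J_i+2d_i+1,\qquad J_{i+1}=N_iJ_i,\qquad d_{i+1}=2d_i+1 .$$
In a product tower, $\Gamma_{i+k}^{N}$ coarsely embeds in $\Gamma_i$ whenever $N\le2^k$. After passing to a subsequence of the tower, we therefore have coarse embeddings
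$$u_0:\Gamma_0^{N_0}\to X,\qquad \iota_i:\Gamma_{i+1}^{N_{i+1}}\to\Gamma_i\quad(i\ge0).$$
Fix base vertices, and put
$$u_{i+1}=u_i\bar\iota_i:\Gamma_{i+1}^{N_{i+1}J_{i+1}}\to X,\qquad K_i=(u_i)_*K(\Gamma_i,N_i,J_i).$$

The complex $K_0$ is the cubical chain complex of $\Gamma_0^{N_0}$. Its augmentation shows that the trivial partition $\mathcal P_0=\{X\}$ $(0,0)$-carries it. Put $s_0=0$.

Proposition 5 now gives, recursively, numbers $R_{i+1}$ and $s_{i+1}$ with the following property:

> If a partition $(d_i,s_i)$-carries $K_i$, then each of its $R_{i+1}$-refinements $(d_{i+1},s_{i+1})$-carries $K_{i+1}$.

This remains true if $R_{i+1}$ is increased, so we may assume $R_1<R_2<\cdots$. The whole sequence has been chosen without reference to any decomposition of $X$.

Suppose that $X$ has sFDC. By (∗), there are partitions $\mathcal P_0,\dots,\mathcal P_n$ such that $\mathcal P_i$ is an $R_i$-refinement of $\mathcal P_{i-1}$ and $\mathcal P_n$ is bounded. By induction, $\mathcal P_n$ $(d_n,s_n)$-carries $K_n$. Since $d_n<N_n$, this contradicts Lemma 3. ∎

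**Proof of Corollary B.** For (1), the constant sequence of Cayley graphs of $G$ is a product tower. Thompson's group $F$ is infinite and finitely generated, and the subgroup fixing $1/2$ is isomorphic to $F\times F$. Moreover $F\le T\le V$ [CFP].

For (2), recall the definition of a branch group $G$ [BGŠ]. It acts faithfully and level-transitively on a locally finite rooted tree in which every vertex has at least two children. Let $\operatorname{rist}(v)$ be the subgroup acting trivially outside the subtree below $v$. Then, for each $n$, the direct product of the groups $\operatorname{rist}(v)$ over the vertices of level $n$ is required to have finite index in $G$.

Suppose that $G$ is finitely generated. Each $\operatorname{rist}(v)$ is a quotient of a finite-index subgroup, so it is finitely generated. The groups $\operatorname{rist}(v)$ on one level are conjugate, and $G$ is infinite, so they are all infinite.

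Choose a ray $v_0,v_1,\dots$ from the root. The group $\operatorname{rist}(v_i)$ contains $\operatorname{rist}(v_{i+1})\times\operatorname{rist}(w)$, where $w$ is a sibling of $v_{i+1}$, and the two factors are isomorphic. So the Cayley graphs of the groups $\operatorname{rist}(v_i)$ form a product tower, and Theorem A applies.

The first Grigorchuk group $\mathfrak G$ is a finitely generated branch group [BGŠ]. It has subexponential growth, so it is amenable [Gr1]. It embeds in a finitely presented amenable group [Gr2], which also fails sFDC by Theorem A. Amenable groups have property A [Yu].

Finally, the action of $\mathfrak G$ on its Stone–Čech compactification is free and amenable. By [GWY, Appendix A], a countable group has FDC if and only if this action has finite dynamical complexity. ∎

## 7. Graphs of nearly polynomial growth

**Proof of Theorem C.** Let $\Gamma$ be a connected graph with a base vertex $o$ and a proper edge colouring by $\{1,2,3\}$. The Cartesian product graph $\Gamma\,\square\,\Gamma$ has a proper edge colouring by $\{1,\dots,6\}$, using $4,5,6$ for the second factor. For odd $L$, define a graph $S_L(\Gamma)$ as follows.

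- Replace each vertex $x$ of $\Gamma\,\square\,\Gamma$ by a *short path* $x_1x_2\cdots x_6$, with edges coloured $1,2,1,2,1$.
- Replace each edge $xy$ of colour $k$ by a *long path* of length $L$ from $x_k$ to $y_k$, with edges coloured $3,1,3,\dots,1,3$.

The graph $S_L(\Gamma)$ is connected and properly $3$-edge-coloured. Give it the base vertex $(o,o)_1$. The operation $S_L$ preserves inclusions and increasing unions of based coloured graphs. The map $x\mapsto x_1$ is a bi-Lipschitz embedding of $\Gamma\times\Gamma$ in $S_L(\Gamma)$.

Choose odd integers $36<L_0<L_1<\cdots$ such that $f(r)\ge2^{i+3}$ whenever $r\ge L_i/2$. Let $*$ be the one-vertex graph, and put
$$\Gamma_i=\bigcup_{n>i}S_{L_i}S_{L_{i+1}}\cdots S_{L_{n-1}}(*).$$
The inclusions here are induced by the base vertices $*\subset S_{L_n}(*)$. Each $\Gamma_i$ is infinite and connected, with maximum degree $3$, and $\Gamma_i=S_{L_i}(\Gamma_{i+1})$. So the $\Gamma_i$ form a product tower, and $\Gamma_0$ does not have sFDC.

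It remains to bound the growth. Let $v_i(r)$ be the largest size of a ball of radius $r$ in $\Gamma_i$.

Collapse each short path, together with the nearer half of each adjacent long path, to a point. This gives a $1$-Lipschitz map $\Gamma_i\to\Gamma_{i+1}\times\Gamma_{i+1}$ whose fibres have at most $6L_i$ vertices. Hence
$$v_i(r)\le6L_i\,v_{i+1}(r)^2.$$

If $1\le r<L_i/2$, a ball of radius $r$ in $\Gamma_i$ meets at most one short path. It is then covered by six paths, each meeting it in at most $2r+1$ vertices. So $v_i(r)\le18r$.

Now let $L_{i-1}/2\le r<L_i/2$ with $i\ge1$. Then $r\ge18$, and $6L_j\le12r$ for all $j<i$. Therefore
$$v_0(r)\le v_i(r)^{2^i}\prod_{j<i}(6L_j)^{2^j}\le(18r)^{2^{i+1}}\le r^{2^{i+2}}\le r^{f(r)}.\qquad ∎$$

## 8. Ordinal complexity and groups of type $FP_\infty$

**Proof of Theorem D.** Every countable elementary amenable group embeds in a finitely generated elementary amenable group [OO]. Put $G_0=\mathbb Z$. For each countable ordinal $\alpha>0$, choose a finitely generated elementary amenable group $G_\alpha$ containing
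$$\bigoplus_{\beta<\alpha}\ \bigoplus_{n\in\mathbb N}G_\beta .$$
Identify each $G_\alpha$ with one of its Cayley graphs.

*Claim.* Let $N\ge J+2d+1$, and let $u:G_\alpha^{NJ}\to X$ be a coarse embedding. If $\mathcal P$ $(d,s)$-carries $u_*K(G_\alpha,N,J)$, then $\mathcal P\notin\mathfrak D_\alpha$.

We prove this by induction on $\alpha$, for all values of the other parameters at once. For $\alpha=0$ it follows from Lemma 3.

Let $\alpha>0$, suppose that $\mathcal P\in\mathfrak D_\alpha$, and take $R$ from Proposition 5. Each class $\mathfrak D_\beta$ is closed under passing to subspaces, as one sees by intersecting decompositions. So by (∗), $\mathcal P$ has an $R$-refinement $\mathcal P'\in\mathfrak D_\beta$ for some $\beta<\alpha$.

Put $M=NJ+2(2d+1)+1$, and apply Proposition 5 to the inclusion $G_\beta^M\le G_\alpha$. It shows that $\mathcal P'$ $(2d+1,s')$-carries $(u\bar\iota)_*K(G_\beta,M,NJ)$ for some $s'$. This contradicts the claim for $\beta$, and completes the induction.

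Now take $X=G_\alpha\times G_\alpha$, $u=\mathrm{id}$ and $(N,J,d,s)=(2,1,0,0)$. The augmentation shows that the claim applies to $\mathcal P=\{X\}$. Hence $\{G_\alpha\times G_\alpha\}\notin\mathfrak D_\alpha$. ∎

**Proof of Theorem E.** Let $P\to\mathbb F_2$ be a resolution by finitely generated free $\mathbb F_2G$-modules, with $P_0=\mathbb F_2G$ and the usual augmentation. For each free generator $c$ and each $\gamma\in G$, position $\gamma c$ at $\gamma$. With $\omega=1$, this makes $P$ a complex over $G$. The trivial partition $(0,0)$-carries it.

Repeated application of Lemma 2 to $P$ produces a sequence $R_1<R_2<\cdots$, as in the proof of Theorem A. If $G$ had sFDC, then some bounded partition $\mathcal P$ would $(d,s)$-carry $P$, for some $d$ and $s$.

Put $N=d+1$ and choose an injective homomorphism $u:\mathbb Z^N\to G$. The complex $K(\mathbb Z,N,1)$ is the cubical chain complex of $\mathbb R^N$. It is a finitely generated free resolution of $\mathbb F_2$ over $\mathbb F_2[\mathbb Z^N]$. The comparison theorem gives a $\mathbb Z^N$-equivariant chain map from it to $P$ that sends $\mathbf o$ to $1$. By equivariance and finite generation, this map is controlled.

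By Lemma 1, $\mathcal P$ $(d,s')$-carries $u_*K(\mathbb Z,N,1)$ for some $s'$. This contradicts Lemma 3. ∎

These results do not decide whether $F$ has property A, or whether sFDC implies FDC.
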